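\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\kk}{\mathsf k}
\newcommand{\X}{\mathcal X}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Jac}{\operatorname{Jac}}

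\title{Codimension One Actions of Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $C^2$, locally free, codimension one actions of a semisimple Lie group $G$ on a closed manifold, up to actions of groups of real rank one. The group has finite center and no compact factors. It need not be simple or split, and nothing is assumed about invariant measures. Away from its compact orbits, such an action is the suspension of a lattice action, or reduces to a rank one factor of $G$, or is the suspension of an action of a parabolic subgroup built from the units of a number field. The proof rests on a measurable, infinitesimal form of a theorem of Tits on flag manifolds. It also gives a structure theorem in arbitrary codimension for higher rank actions without positive transverse Lyapunov exponents.
\end{abstract}
\maketitle

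\section{Introduction}

The Zimmer program asks to what extent the actions of higher rank semisimple Lie groups on closed manifolds are algebraic. On the measurable side, Nevo and Zimmer \cite{NZ} showed that an ergodic stationary measure of a higher rank simple group $G$ is either invariant or has a flag manifold $G/Q$ as a factor. Arosemena Serrato \cite{AS25} found a smooth counterpart for locally free actions with orbits of codimension one. He assumes that $G$ is simple and split, and that some measure invariant under a minimal parabolic subgroup is ergodic for the kernel of each simple root. He concludes that the manifold is finitely covered by $G/\Gamma\times S^1$ or fibers equivariantly over some $G/Q$. In \cite{AS26} he removed the splitness and ergodicity assumptions and showed that the second alternative never occurs for simple groups.

In this paper we treat semisimple groups, for which the answer is different: the parabolic alternative does occur, and it is governed by number fields. Throughout, $G$ is a connected semisimple Lie group of real rank at least two, with finite center and no compact factors. Its simple factors are $G_1,\dots,G_\ell$, and $G_i'$ is the product of the factors other than $G_i$.

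Suppose a group $\Lambda$ acts on a manifold $F$ and $p:\Lambda\to G$ is a homomorphism. We let $\Lambda$ act on $G\times F$ by $\lambda(g,y)=(gp(\lambda)^{-1},\lambda y)$. When this action is free and proper, $G$ acts locally freely on $(G\times F)/\Lambda$ by left multiplication. For a closed subgroup $S\le G$ acting on $F$, the same formula defines the \emph{suspension} $G\times_SF$.

Let $\kk\ne\Q$ be a number field with a real place $v_0$, ring of integers $\mathcal O$, and group of totally positive units $\mathcal O_+^\times$. The group $\Lambda_\kk=\mathcal O_+^\times\ltimes\mathcal O$ acts by affine maps on each archimedean completion $\kk_v$. This embeds it in $G_\kk\times\Aff(\R)$, where $\R=\kk_{v_0}$ and
\[
G_\kk=\prod_{v\mid\infty,\ v\ne v_0}\PSL(2,\kk_v).
\]
By Dirichlet's unit theorem, $(G_\kk\times\R)/\Lambda_\kk$ is a closed manifold. We say that an action of $G$ is of \emph{number field type} if $\Ad G=G''\times G_\kk$, with $G''$ possibly trivial, and the action is equivariantly diffeomorphic to $(G\times\R)/\Lambda$, where $\Lambda\le G\times\Aff(\R)$ has image in $\Ad G\times\Aff(\R)$ commensurable with $\Gamma''\times\Lambda_\kk$ for some cocompact lattice $\Gamma''\le G''$. Such an action is the suspension of the action of a proper parabolic subgroup $Q$ on $(Q\times\R)/\Lambda$. In particular it has no invariant probability measure. For example, each totally real cubic field gives an action of $\PSL(2,\R)\times\PSL(2,\R)$ on a closed $7$-manifold.

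The compact orbits of a locally free action are homogeneous spaces $G/\Gamma$, and in codimension one their union is closed. Our main result describes the rest of the manifold.

\begin{theorem}\label{main}
Let $G$ act locally freely and in a $C^2$ manner on a closed connected manifold $M$ of dimension $\dim G+1$. Let $\Omega$ be a connected component of the complement of the union of the compact orbits. Then at least one of the following holds:
\begin{enumerate}
\item $\Omega$ is equivariantly diffeomorphic to the suspension $G\times_\Gamma I$ of a $C^2$ action of a cocompact lattice $\Gamma\le G$ on a circle or an open interval $I$;
\item $\Omega=M$, and the action is of number field type;
\item for some factor $G_i$ of real rank one, every orbit of $G_i'$ in $\Omega$ is compact.
\end{enumerate}
The diffeomorphisms in \textup{(1)} and \textup{(2)} are $C^1$, and they are $C^\infty$ if the action is $C^\infty$.
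\end{theorem}

If there is no invariant probability measure, then $\Omega=M$. In case (3) the dynamics is that of $G_i$ on the space of $G_i'$-orbits. This case cannot be avoided, since any locally free codimension one action of $G_i$ can be multiplied by a compact quotient of $G_i'$. We do not classify actions of rank one groups. The passage to components is also necessary, because the two factors of a lattice $\Gamma_1\times\Gamma_2$ in $\PSL(2,\R)^2$ can act on the circle with disjoint supports. Excluding reductions to rank one leaves a short global list.

\begin{corollary}\label{irreducible}
In the setting of Theorem \ref{main}, suppose that $G_i'$ has no compact orbit whenever $G_i$ has real rank one. Then one of the following holds:
\begin{enumerate}
\item $M$ is the suspension of an action of a cocompact lattice $\Gamma$ on the circle which is topologically conjugate to an isometric action. If no irreducible factor of $\Gamma$ has rank one, then $M$ is finitely covered by $G/\Gamma^*\times S^1$ for some lattice $\Gamma^*$, with $G$ acting trivially on $S^1$.
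\item The action is of number field type.
\item A finite cover of $M$ is equivariantly homeomorphic to a finite cover of $G/\Gamma\times\R\mathrm P^1$, where $\Gamma$ is a cocompact lattice and $G$ acts on $\R\mathrm P^1$ through a surjection onto $\PSL(2,\R)$.
\end{enumerate}
\end{corollary}

For simple $G$ the hypothesis is empty and only $G/\Gamma^*\times S^1$ remains. This gives an independent proof of the results of \cite{AS25,AS26}.

When all factors have higher rank, most of our argument uses codimension one only to control the sign of a Lyapunov exponent. We call an action \emph{non-expanding} if no probability measure invariant under a minimal parabolic subgroup $P$ has a positive transverse exponent on the Weyl chamber of $P$; see Definition \ref{NE}. This is automatic in codimension one. It also holds for $G/\Gamma\times G/Q$, for every parabolic subgroup $Q$.

\begin{theorem}\label{anycodim}
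Suppose that every $G_i$ has real rank at least two. Consider a $C^\infty$, locally free, non-expanding action of $G$ on a closed connected manifold $M$ of any dimension. Then $M$ is smoothly and equivariantly diffeomorphic to some $(G\times F)/\Lambda$. If $G$ is simple, then $M$ is the suspension of an action of a cocompact lattice, or $M$ is the suspension of an action of a proper parabolic subgroup, or $p(\Lambda)$ is dense in $G$.
\end{theorem}

In the last case the copies of $F$ form an invariant minimal Lie foliation transverse to the orbits. Irreducible lattices in $G\times G$ give examples; we do not classify this case further.

The rigidity of codimension one actions has a long history, which includes the work of Ghys \cite{Ghys85} on the affine group. Stuck and Zimmer \cite[Theorem 5.1]{SZ} treated semisimple groups with property (T) in the presence of an invariant probability measure. For suspensions of lattice actions, the relevant result is the theorem of Ghys \cite{Ghys99} on actions on the circle. The groups $\Lambda_\kk$ are familiar from Inoue surfaces and from the manifolds of Oeljeklaus and Toma \cite{OT}. Related arithmetic classifications appear in the work of Epstein \cite{Eps} on transversely hyperbolic flows and of Flamencourt and Zeghib \cite{FZ}.

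Our main idea is to compare neighboring orbits at infinity, as in Mostow's rigidity theorem \cite{Mos}. Zimmer \cite{Zim} and Meigniez and Nozawa \cite{MN} applied rigidity theory to Lie foliations with locally symmetric leaves, where neighboring leaves remain at bounded distance. In our setting they need not, and the comparison exists only to first order and in almost every direction. The sign of the transverse exponent in codimension one goes back to Deroin and Kleptsyn \cite{DK}, and we obtain it by an entropy argument as in \cite{AS25}. Transverse Lie flows are also used in \cite{AS26}, where they are built from Pesin manifolds.

\subsection{Outline of the proof}

In Section \ref{exponents} we show that, at every point of $M$, the transverse derivative grows subexponentially in almost every direction of $G$. In Section \ref{boundary} we use this to attach to each $v\in TM$ a measurable vector field $f_v$ on the flag manifold of $G$. This field projects to every partial flag manifold. We prove that, on a higher rank factor, such a field comes from the Lie algebra.

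On an open invariant set where the same holds for all factors, $v\mapsto f_v$ is an invariant connection. In Section \ref{integration} we show that it is flat and smooth, which proves Theorem \ref{anycodim}. In codimension one a flat connection on $M$ defines a Lie flow. In Section \ref{flows} we show that this leads to a lattice or to a number field.

Section \ref{rankone} deals with the rank one factors, for which $f_v$ need not come from the Lie algebra. We study the three types of minimal set of the orbit foliation, and show that a failure of rigidity forces some $G_i'$ to have compact orbits. Section \ref{end} completes the proofs.

\section{Preliminaries}

\subsection{Notation}

In Sections \ref{exponents}, \ref{boundary} and \ref{rankone} we replace $G$ by a finite cover, so that $G=G_1\times\dots\times G_\ell$. This does not affect the objects constructed on $M$.

Fix an Iwasawa decomposition $G=KAN$. Let $\fa^+$ be the closed positive Weyl chamber, $P\supset AN$ the minimal parabolic subgroup, and $P^-$ its opposite. For $H\in\fa^+$, let $\fn_H$, $\fn_H^-$ and $\fq_H$ be the sums of the eigenspaces of $\operatorname{ad}H$ with positive, negative and nonpositive eigenvalues. Let $N_H$ and $N_H^-$ be the corresponding unipotent groups, and $Q_H\supset P^-$ the corresponding parabolic group. If $a=\exp H$ and $q$ ranges over a compact subset of $Q_H$, the elements $a^nqa^{-n}$, $n\ge0$, stay bounded.

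All actions are locally free and at least $C^2$, and $M$ is closed and connected. We identify the tangent spaces of the orbits with $\g$, on which $G$ acts by $\Ad$. Put $E=TM/\g$, and write $\|g|E_x\|$ for the norm of $g:E_x\to E_{gx}$.

Identify $E$ with a smooth complement of $\g$, and let $\phi_x$ be the restriction to $E_x$ of a Riemannian exponential map. For a $C^\infty$ action we make these choices $K$-invariant. For small $s\in E_x$, there are unique $\rho_{g,x}(s)\in G$ near $g$ and $h_{g,x}(s)\in E_{gx}$ near $0$ such that
\begin{equation}\label{holonomy}
\rho_{g,x}(s)\,\phi_x(s)=\phi_{gx}(h_{g,x}(s)).
\end{equation}
These maps are as smooth as the action, with uniform domains and bounds for $g$ in a compact set. The derivative of the \emph{holonomy} $h_{g,x}$ at $0$ is $g|E_x$. Near $s=0$,
\begin{equation}\label{cocycle}
h_{g'g,x}=h_{g',gx}\circ h_{g,x},\qquad
\rho_{g'g,x}(s)=\rho_{g',gx}(h_{g,x}(s))\,\rho_{g,x}(s).
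\end{equation}

\begin{definition}\label{NE}
For a probability measure $\mu$ invariant under $\exp H$, put
\[
\lambda_\mu(H)=\inf_{n\ge1}\frac1n\int\log\|\exp(nH)|E_x\|\,d\mu(x).
\]
The action is \emph{non-expanding} if $\lambda_\mu(H)\le0$ for every $P$-invariant $\mu$ and every $H\in\fa^+$.
\end{definition}

In codimension one, $\lambda_\mu$ is a linear form on $\fa$ whenever $\mu$ is $A$-invariant.

\subsection{Invariance from entropy}

\begin{theorem}[{\cite{LY}; see \cite[Theorem 9.5]{Brown}}]\label{LY}
Let $a=\exp H$ with $H\in\fa^+$, let $\nu$ be an ergodic $a$-invariant probability measure, and put $J=\log\det(\Ad(a)|\fn_H)$. If $\nu$ is $N_H$-invariant, then its entropy is at least $J$. If its entropy is at least $J$ and its stable manifolds are the $N_H^-$-orbits, then $\nu$ is $N_H^-$-invariant.
\end{theorem}

\subsection{Codimension one foliations}

A minimal set of a codimension one foliation of $M$ is a compact leaf, or all of $M$, or \emph{exceptional}, that is, transversally a Cantor set. A leaf in an exceptional minimal set is \emph{semiproper} if it passes through an endpoint of a gap of this Cantor set.

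\begin{theorem}\label{foliations}
Consider a transversely oriented $C^2$ foliation of codimension one of a closed manifold.
\begin{enumerate}
\item \textup{(Haefliger, see \cite{CC}.)} The union of the compact leaves is closed.
\item \textup{(Sacksteder, see \cite{CC}.)} An exceptional minimal set supports no transverse invariant measure.
\item \textup{(Duminy, see \cite{CC02}.)} A semiproper leaf of an exceptional minimal set has infinitely many ends.
\end{enumerate}
\end{theorem}

We also use Thurston's stability theorem: a nontrivial finitely generated group of germs of $C^1$ diffeomorphisms of $[0,\infty)$ at $0$ has a nonzero homomorphism to $\R$. For this, and for the theorems of Denjoy, Plante and Sternberg used below, see \cite{Navas}.

\begin{theorem}[Carri\`ere \cite{Car}]\label{carriere}
For a one-dimensional Lie foliation of a closed manifold, the closure of the holonomy group has abelian identity component.
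\end{theorem}

This applies to $C^1$ Lie foliations as well. Indeed, the developing map is a section of a flat bundle, and a smooth approximation of that section defines a Lie foliation with the same holonomy.

\subsection{Subgroups and representations}

A cocompact lattice in $G$ is virtually a product of irreducible lattices in normal subgroups, which we call its irreducible factors. A factor of rank at least two has no nonzero homomorphism to $\R$ \cite{Mar}. A homomorphism close to the inclusion of a cocompact lattice again has a cocompact lattice as its image \cite{Weil}.

\begin{theorem}[Witte \cite{Witte}]\label{witte}
Let $S\le G$ be closed and cocompact. There is a parabolic subgroup $Q\supset S$, with Levi decomposition $Q=LU$, such that $S^0=XYU$. Here $X$ is a product of noncompact simple factors of $L$, and $Y$ is a connected subgroup of the product of the center and the compact factors of $L$.
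\end{theorem}

\begin{theorem}[{Shalom \cite[Theorem 3.1]{Sha}}]\label{shalom}
For a unitary representation $\mathcal H$ of $G_1\times\dots\times G_\ell$, the reduced first cohomology is the direct sum of the spaces $\overline H{}^1(G_i,\mathcal H^{G_i'})$.
\end{theorem}

\begin{theorem}[Ghys \cite{Ghys99}]\label{ghys}
Let an irreducible lattice of $G$ act on $S^1$ by orientation preserving $C^1$ diffeomorphisms, with no invariant probability measure. Then there are a surjection $G\to\PSL(2,\R)$ and an equivariant, continuous, locally monotone surjection $S^1\to\R\mathrm P^1$.
\end{theorem}

\section{Lyapunov exponents transverse to the orbits}\label{exponents}

\subsection{The sign of the transverse exponent}

\begin{lemma}\label{sign}
A codimension one action is non-expanding. Suppose moreover that a $P$-invariant probability measure $\mu$ is supported on a closed invariant set which carries no $G$-invariant probability measure. Then $\lambda_\mu<0$ on the interior of $\fa^+$.
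\end{lemma}

\begin{proof}
Let $\mu$ be $P$-invariant and let $H\in\fa^+\setminus\{0\}$ satisfy $\lambda_\mu(H)\ge0$. Put $a=\exp H$. By Mautner's lemma, almost every $a$-ergodic component of $\mu$ is $N_H$-invariant. Choose such a component $\nu$ with $\lambda_\nu(H)\ge\lambda_\mu(H)$. Its stable manifolds are the $N_H^-$-orbits, so $\nu$ is $N_H^-$-invariant by Theorem \ref{LY}.

Thus $\nu$ is invariant under the product $G_H$ of those simple factors in which $H$ has a nonzero component. The map $g\mapsto\int\log\|g|E_x\|\,d\nu$ is a homomorphism $G_H\to\R$, so it vanishes. Hence $\lambda_\mu(H)=0$. If $H$ is regular, then $G_H=G$, which gives the second assertion.
\end{proof}

\subsection{Subexponential growth in almost every direction}

For $a=\exp H$ and $\varepsilon>0$, put
\[
C_{H,\varepsilon}(x)=\sup_{0\le i\le j}e^{-\varepsilon j}\,\|a^{j-i}|E_{a^ix}\|\in[1,\infty].
\]
Let $m_K$ be the Haar probability measure of $K$.

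\begin{proposition}\label{tight}
For a non-expanding action, $H\in\fa^+$ and $\varepsilon>0$, we have
\[
\lim_{R\to\infty}\ \sup_{x\in M}\ m_K\{k:C_{H,\varepsilon}(kx)>R\}=0.
\]
\end{proposition}

The correlation estimate in the proof is in the spirit of \cite{CE}.

\begin{proof}
Let $\mathcal I$ be the compact convex set of probability measures invariant under $a$ and $N_H$. The amenable group $P\cap Z_G(H)$ acts on $\mathcal I$ and preserves the upper semicontinuous affine function $\nu\mapsto\lambda_\nu(H)$. The maximum of this function is therefore attained at a $P$-invariant measure, and is at most $0$. By subadditivity and compactness, there is $n_0$ such that
\[
\varphi(x)=n_0^{-1}\log\|a^{n_0}|E_x\|
\]
has integral less than $\varepsilon/2$ for every $\nu\in\mathcal I$.

Let $\mathcal B$ be the span of the functions $u\circ a-u$ and $Xu$, where $u\in C^\infty(M)$ and $X$ is a root vector in $\fn_H$. The probability measures annihilating $\mathcal B$ are those in $\mathcal I$. By the Hahn--Banach theorem, $\varphi<\varepsilon/2+\psi$ for some $\psi\in\mathcal B$. Write $S_n\psi=\sum_{j<n}\psi\circ a^j$. Subadditivity gives a constant $C$ with
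\begin{equation}\label{birkhoff}
\log\|a^{j-i}|E_{a^iy}\|\le \varepsilon j/2+|S_j\psi(y)|+|S_i\psi(y)|+C
\qquad(0\le i\le j,\ y\in M).
\end{equation}

The terms $u\circ a-u$ have bounded Birkhoff sums. Consider a term $Xu$, where $\Ad(a)X=e^cX$ and $c>0$. Put $Y_n(g)=(Xu)(a^ngx)$, and let $D$ be differentiation along left multiplication by $\exp(tX)$. Then
\[
Y_n=e^{-cn}D[u(a^ngx)],\qquad |DY_m|\le Ce^{cm}.
\]
Let $\theta$ be a smooth, compactly supported probability density on $G$. Integration by parts gives
\[
\Big|\int Y_nY_m\theta\,dg\Big|\le Ce^{-c|n-m|},
\]
uniformly in $x$. So $n^{-1}\sum_{j<n}Y_j$ has second moment $O(1/n)$. Apply Chebyshev's inequality when $n$ is a square, and use boundedness of the $Y_j$ between consecutive squares. For each $\eta>0$, the set of $g$ with $\sup_{n\ge n_1}|S_n\psi(gx)|/n>\eta$ then has $\theta$-measure $O(n_1^{-1/2})$, uniformly in $x$.

By \eqref{birkhoff}, this proves the statement with $\theta\,dg$ in place of $m_K$. Finally, $G=P^-K$, and $C_{H,\varepsilon}(py)$ is comparable to $C_{H,\varepsilon}(y)$ for $p$ in a compact subset of $P^-$. The statement for $m_K$ follows.
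\end{proof}

\section{Vector fields on the flag manifold}\label{boundary}

In this section the action is non-expanding. Let $\X$ be the space of measurable maps $f:G\to\g/\fp^-$ with $f(pg)=\Ad(p)f(g)$ for $p\in P^-$, modulo null sets. These are the measurable vector fields on the flag manifold. With the topology of convergence in measure on $K$, the space $\X$ is a metrizable topological vector space. The group $G$ acts continuously on it by right translations. We regard $\g$ as a submodule of $\X$, the element $X$ corresponding to $g\mapsto\Ad(g)X$.

We call $f\in\X$ \emph{projectable} if, for each $H\in\fa^+$, its reduction modulo $\fq_H$ agrees almost everywhere with a $Q_H$-equivariant map $G\to\g/\fq_H$.

\subsection{The vector field of a tangent vector}

\begin{proposition}\label{fv}
There is a continuous, equivariant, fiberwise linear map $TM\to\X$, $v\mapsto f_v$, which is the identity on $\g$ and takes projectable values.
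\end{proposition}

\begin{proof}
Call $x$ \emph{$H$-good} if $\limsup n^{-1}\log\|\exp(nH)|E_x\|\le0$. The set of $H$-good points is $Q_H$-invariant. The upper limit is a Lipschitz function of $H$. Hence, by Proposition \ref{tight}, for every $x$ and almost every $g$ the point $gx$ is $H$-good for all $H\in\fa^+$.

Fix a continuous projection $\omega_0:TM\to\g$, and put $a=\exp H$. The form $v\mapsto\omega_0(av)-\Ad(a)\omega_0(v)$ factors through $E$, and $\Ad(a)^{-1}$ contracts $\g/\fq_H$. So at an $H$-good point the limit
\begin{equation}\label{limit}
\omega_H(v)=\lim_{n\to\infty}\Ad(a^{-n})\,\omega_0(a^nv)\in\g/\fq_H
\end{equation}
exists. The sequence $y_n=\omega_0(a^nv)$ satisfies $y_{n+1}=\Ad(a)y_n+e_n$ with $e_n$ subexponential. Sum forwards in $\fq_H$ and backwards in $\fn_H$. This shows that $|a^nv|$ grows subexponentially if $\omega_H(v)=0$. Otherwise its exponential rate is at least the least positive eigenvalue of $\operatorname{ad}H$. Thus $\omega_H(v)$ is the class of those $X\in\g$ for which $a^n(v-X)$ grows subexponentially. In particular $\omega_H$ is $Q_H$-equivariant and independent of $\omega_0$.

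Fix a regular $H_0\in\fa^+$ and define $f_v(g)=\omega_{H_0}(gv)$. Linearity, equivariance and the identity $f_X=X$ are immediate. By Proposition \ref{tight}, the convergence in \eqref{limit} at $kv$ holds in measure on $K$, uniformly for $v$ in bounded subsets of $TM$. This gives continuity.

For projectability, let $x$ be $H$-good for all $H\in\fa^+$, and let $v\in T_xM$ satisfy $\omega_{H_0}(v)=0$. The growth rate of $\exp(nH)v$ is a Lipschitz function of $H$. For regular $H$ it is either nonpositive or at least $\min_{\alpha>0}\alpha(H)$. By connectedness it is nonpositive on the open chamber, and hence on $\fa^+$. So $\omega_H(v)=0$. It follows that $\omega_H=\omega_{H_0}$ modulo $\fq_H$ at $x$, which proves that every $f_v$ is projectable.
\end{proof}

\subsection{A measurable version of the theorem of Tits}

The next statement is an infinitesimal analogue of the theorem of Tits used in \cite[\S16]{Mos}. It assumes no integrability.

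\begin{proposition}\label{tits}
If $G$ is simple of real rank at least two, then every projectable vector field belongs to $\g$.
\end{proposition}

\begin{proof}
For a simple root $\alpha$, put $\fq_\alpha=\fp^-+\g_\alpha+\g_{2\alpha}$, and let $K_\alpha$ be the identity component of $K\cap Q_\alpha$. Let $\beta$ be the highest root, and let $\pi:\g\to\g/[\fn^-,\g]\cong\g_\beta$ be the projection. As the rank is at least two, $\pi$ vanishes on every $\fq_\alpha$. Put
\[
\mathcal S=\{\pi f:f\text{ is projectable}\}.
\]

\emph{Step 1: $\mathcal S$ is finite-dimensional.} The functions $l\mapsto\pi\Ad(l)w$ on $K_\alpha$, for $w\in\g/\fq_\alpha$, form a finite-dimensional space of continuous functions. So there is $c>0$ such that each of them has norm at least half its maximum on a set of Haar measure at least $c$. For $\varphi\in\mathcal S$ and almost every $k\in K$, projectability therefore gives
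\begin{equation}\label{remez}
m_{K_\alpha}\{l:|\varphi(lk)|\ge|\varphi(k)|/2\}\ge c.
\end{equation}
The Lie algebras of the $K_\alpha$ generate that of $K$. Hence some product map $K_{\alpha_n}\times\dots\times K_{\alpha_1}\to K$ is a submersion at one point, and so almost everywhere by analyticity. The convolution $\kappa$ of the corresponding Haar measures is then absolutely continuous. Iterating \eqref{remez} gives
\[
\kappa\{l:|\varphi(lk)|\ge2^{-n}|\varphi(k)|\}\ge c^n.
\]
So there is $\eta>0$, independent of $\varphi$, with $m_K\{|\varphi|\ge2^{-n}|\varphi(k)|\}\ge\eta$ for almost every $k$.

It follows that $\varphi$ is essentially bounded on $K$, and that $\|\varphi\|_\infty\le C\|\varphi\|_2$ with $C=2^n\eta^{-1/2}$. We finish by a classical argument of Grothendieck. If $\varphi_1,\dots,\varphi_r\in\mathcal S$ are orthonormal, then $\sum_j|\varphi_j(k)|^2\le C^2\dim\g_\beta$ almost everywhere. Integrating bounds $r$.

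\emph{Step 2: $\mathcal S=\pi(\g)$.} The space $\mathcal S$ is a finite-dimensional $G$-module of locally bounded functions. Convolution with a suitable approximate identity is invertible on it, so its elements are continuous. Evaluation at $e$ is a $P^-$-equivariant map $\mathcal S\to\g/[\fn^-,\g]$.

By highest weight theory, for finite-dimensional modules $V$ and $V'$, every $\g_0$-map $V/\fn^-V\to V'/\fn^-V'$ is induced by a $\g$-map. Here $\g_0$ is the centralizer of $\fa$. So there is a $G$-map $T:\mathcal S\to\g$ with $\varphi(e)=\pi T\varphi$. Then $\varphi(g)=\pi\Ad(g)T\varphi$ for all $g$.

\emph{Step 3.} Let $f$ be projectable. After subtracting an element of $\g$, we may assume $\pi f=0$. Let $W\supset\fp^-$ be the smallest subspace of $\g$ such that $f$ takes values in $W/\fp^-$ almost everywhere on $G$. It is $P^-$-invariant, so it is the sum of its intersections $W_\gamma$ with the weight spaces. Also $W_\beta=0$, and $W+\fq_\alpha$ is $Q_\alpha$-invariant for each simple root $\alpha$.

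Suppose $W\neq\fp^-$. Take a positive root $\gamma$ of maximal height with $W_\gamma\ne0$. There is a simple root $\alpha$, not proportional to $\gamma$, with $[\g_\alpha,W_\gamma]\ne0$. Indeed, if $\gamma$ is a multiple of a simple root, take $\alpha$ adjacent to that root in the Dynkin diagram. Otherwise, use that the centralizer of $\fn$ is $\g_\beta$. Invariance of $W+\fq_\alpha$ now gives $W_{\gamma+\alpha}\ne0$, a contradiction. So $f=0$.
\end{proof}

\subsection{The contribution of each simple factor}

We return to semisimple $G$. Let $\X_i$ be the space of measurable vector fields on the flag manifold of $G_i$. Apply projectability with $H$ regular in $\g_i$. It shows that the $\g_i$-component $f^i_v$ of $f_v$ depends only on the coordinate in $G_i$. Thus $f_v^i$ is a projectable element of $\X_i$, and
\begin{equation}\label{invariance}
f^i_{gv}=f^i_v\quad(g\in G_i'),\qquad f^i_{gv}=gf_v^i\quad(g\in G_i).
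\end{equation}
The map $f^i$ induces a continuous map $\bar f^i$ from $E$ to the Hausdorff space $\X_i/\g_i$. Put
\[
O_i=\{x\in M:\bar f^i\text{ does not vanish identically on }E_x\}.
\]
This set is open and $G$-invariant. By Proposition \ref{tits}, it is empty unless $G_i$ has rank one.

\begin{lemma}\label{Oi}
\begin{enumerate}
\item If $\inf_{g\in G_i'}\|g|E_x\|=0$, then $x\notin O_i$.
\item No $G_i$-invariant subspace of $\X_i$ contains $\g_i$ as a hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{invariance}, the continuity of $\bar f^i$ and the compactness of $M$. For the second, complete reducibility would give a nonzero invariant vector field. There is none, because $A$ fixes no nonzero vector of $\g/\fp^-$.
\end{proof}

\section{Construction of the transverse foliation}\label{integration}

In this section the action is non-expanding, and it is either $C^\infty$ or of codimension one. Let $\Omega$ be a connected open invariant set disjoint from every $O_i$. Over the closure of $\Omega$, the formula $\omega(v)=f_v$ defines a continuous equivariant projection $\omega:TM\to\g$. We call a curve \emph{horizontal} if it is tangent to $\ker\omega$.

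\begin{proposition}\label{product}
There is an equivariant diffeomorphism $\Omega\cong(G\times F)/\Lambda$, with $F$ connected and simply connected, such that the copies of $F$ are tangent to $\ker\omega$. It is $C^1$, and it is $C^\infty$ if the action is $C^\infty$.
\end{proposition}

\subsection{Approximation of parallel transport}

Let $x\in\Omega$, and let $s:[0,1]\to E_x$ be a short piecewise $C^1$ path from $0$ with $\phi_x(s(t))\in\Omega$. The curve $c(t)\phi_x(s(t))$ is horizontal exactly when $c^{-1}\dot c=-\omega(D\phi_x\dot s)$. This equation has a unique solution with $c(0)=e$. Write $c[s]=c(1)$. The distance from $c[s]$ to $e$ is at most a constant times the length of $s$.

\begin{lemma}\label{approx}
Suppose the action is $C^\infty$. Given $m\ge2$ and $\eta>0$, there are $C$ and $r_0$ with the following property. For $x\in\Omega$ and $r<r_0$, there is a smooth map $\Phi$ from the ball $B_r\subset E_x$ to $\g$ such that $\Phi(0)=0$, its derivatives of order at most $m+1$ are bounded by $r^{-\eta}$, and
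\[
|\log c[s]-\Phi(s(1))|\le Cr^{m+1}
\]
for every path $s$ as above of length at most $r$.
\end{lemma}

\begin{proof}
Fix $a=\exp H$ with $H$ regular, and let $o$ be the base point of $G/P^-$. There are a ball around $o$ and $\theta<1$ such that every element close to $a^{-1}$ maps this ball to itself with Lipschitz constant at most $\theta$. Let $n$ be the least integer with $\theta^n\le r^{m+1}$.

Suppose first that $C_{H,\varepsilon}(x)\le R$. Write $h_j=h_{a,a^jx}$, $\rho_j=\rho_{a,a^jx}$, and $h^{(j)}=h_{j-1}\circ\dots\circ h_0$. All products $Dh_{j-1}(0)\cdots Dh_i(0)$ with $i\le j\le n$ have norm at most $L=Re^{\varepsilon n}$. If $nL^2r$ is small, variation of constants shows that the $h^{(j)}$ are defined on $B_r$, and that the corresponding products of derivatives along orbits starting in $B_r$ have norm at most $2L$. By induction on the order, the derivatives of $h^{(j)}$ up to order $m+1$ are bounded by $C(nL)^{e_m}$, where $e_m$ depends only on $m$.

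For $z\in B_r$ define $\Xi_n(z)=o$ and
\[
\Xi_j(z)=\rho_j(h^{(j)}z)^{-1}\,\Xi_{j+1}(z)\qquad(0\le j<n).
\]
Each step is a $\theta$-contraction in its second argument. So the derivatives of $\Xi_0$ satisfy bounds of the same form, with a larger $e_m$. Also $\Xi_0(0)=o$. Since $n=O(\log(1/r))$, we can choose $\varepsilon$, depending only on $m$ and $\eta$, so that $nL$ is bounded by as small a power of $1/r$ as we need when $r$ is small.

Put $c_j=c[h^{(j)}\circ s]$. These elements are close to $e$. As $a$ preserves horizontal curves,
\[
c_{j+1}=a\,c_j\,\rho_j(h^{(j)}s(1))^{-1}.
\]
Since $ao=o$, the points $c_j^{-1}o$ satisfy the same recursion as $\Xi_j(s(1))$. Therefore
\begin{equation}\label{flag}
d\big(c[s]^{-1}o,\ \Xi_0(s(1))\big)\le C\theta^n\le Cr^{m+1}.
\end{equation}

The conjugates of $\fp^-$ have zero intersection. So there are $k_1,\dots,k_q\in K$ such that $X\mapsto(k_j\exp(-X)k_j^{-1}o)_j$ is an immersion at $0\in\g$. It has a smooth local left inverse, with uniform bounds when the $k_j$ vary in small neighborhoods. By Proposition \ref{tight}, there is $R$ such that, for every $x$, we can choose the $k_j$ in these neighborhoods with $C_{H,\varepsilon}(k_jx)\le R$. Apply \eqref{flag} at each $k_jx$, noting that $c[k_js]=k_jc[s]k_j^{-1}$. Composing with the left inverse gives $\Phi$.
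\end{proof}

\subsection{Integration of the connection}

\begin{proof}[Proof of Proposition \ref{product}]
We first find, over any small transversal $\phi:T\to\Omega$, a map $c:T\to G$ such that $t\mapsto c(t)\phi(t)$ is horizontal. In codimension one this is the ordinary differential equation above, and $c$ is $C^1$.

Suppose the action is $C^\infty$. By Lemma \ref{approx} with $m=2$, parallel transport around a coordinate rectangle in $T$ of diameter $r$ is $O(r^3)$-close to $e$. Transport around a fixed rectangle is a product of $O(r^{-2})$ bounded conjugates of such elements, so it is trivial. Hence $c$ exists and is $C^1$. Now take $m$ arbitrary and $\eta$ small. Lemma \ref{approx}, a smooth change of transversal and Taylor's formula show that, on every ball of radius $r$, the map $c$ is within $O(r^{m+1/2})$ of a polynomial of degree $m$ in coordinates. By Campanato's characterization of H\"older spaces \cite{Cam}, $c$ is $C^m$. So $c$ is smooth.

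The maps $g\,c(t)\phi(t)\mapsto g$ are local equivariant submersions with kernel $\ker\omega$. On overlaps they differ locally by right translations. They therefore assemble into a $\widetilde G$-equivariant submersion $\widetilde\Omega\to\widetilde G$ of universal covers. If $F$ is the fiber over $e$, then $(g,y)\mapsto gy$ is a diffeomorphism $\widetilde G\times F\to\widetilde\Omega$. Deck transformations commute with $\widetilde G$ and permute the fibers, so they have the form $(g,y)\mapsto(gp(\lambda)^{-1},\lambda y)$. The kernel of $\widetilde G\to G$ acts by deck transformations, and dividing by it gives the proposition.
\end{proof}

The manifold $F$ is also the orbit space of $\widetilde\Omega$. With the resulting differentiable structure, $\Lambda$ acts on $F$ as smoothly as $G$ acts on $M$. The copies of $F$ form a Lie foliation with holonomy group $p(\Lambda)$.

\begin{proof}[Proof of Theorem \ref{anycodim}]
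All the sets $O_i$ are empty, so Proposition \ref{product} applies to $M$. Let $S$ be the closure of $p(\Lambda)$. The smooth equivariant map $M\to G/S$ shows that $S$ is cocompact. If $G$ is simple, Theorem \ref{witte} shows that $S$ is discrete, or lies in a proper parabolic subgroup, or equals $G$. A manifold with an equivariant map to a homogeneous space is the suspension of its fiber, and the theorem follows.
\end{proof}

\begin{remark}
Non-expansion cannot be omitted. Let $\mathrm{SO}(p,q)^0$ act on a compact quotient of $\mathrm{SO}(p,q+1)^0$, with $p\ge3$ and $q\ge2$. The only continuous invariant complement to the orbits is given by the standard representation, and it is not integrable.
\end{remark}

\section{Lie flows and number fields}\label{flows}

\begin{proposition}\label{arithmetic}
Suppose the action has codimension one and every $O_i$ is empty. Then it is the suspension of an action of a cocompact lattice on the circle, or it is of number field type.
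\end{proposition}

\begin{proof}
Write $M=(G\times F)/\Lambda$ with $F$ a line, and put $\Gamma=p(\Lambda)$. The group $\overline\Gamma$ is cocompact. If $\Gamma$ is discrete, then $M$ is the suspension of its action on the circle $F/\ker p$. Assume that $\Gamma$ is not discrete. Then $p$ is injective, since otherwise $F/\ker p$ would be compact and $\Gamma$ would act properly on $G$.

\emph{Step 1: an affine coordinate on $F$.} By Theorem \ref{carriere}, $\overline\Gamma{}^0$ is abelian. Apply Theorem \ref{witte} to $\overline\Gamma$. Then $X$ is trivial. The group $Y$ centralizes $U$, so it lies in the product of the simple factors of $G$ contained in $Q$; hence it is trivial too. Thus $\Gamma\le Q$ and $\overline\Gamma{}^0=U\neq\{e\}$.

Since $Q/\overline\Gamma$ is compact, there is $\gamma\in\Lambda$ such that all eigenvalues of $p(\gamma)$ on $\fu$ have modulus less than one. To find it, take $p(\gamma)$ at bounded distance from a central element of $L$ which contracts $\fu$ strongly.

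The abelian group $\Lambda_0=p^{-1}(U)$ acts properly and cocompactly on $U\times F$, so it is finitely generated. Stabilizers of points of $F$ have discrete image in $G$, while $p(\Lambda_0)$ is dense in $U$. So $\Lambda_0$ has no global fixed point, and in particular it preserves orientation. By Plante's theorem it preserves a Radon measure on $F$. Let $\tau:\Lambda_0\to\R$ be the translation number.

The kernel of $\tau$ consists of the elements with a fixed point, so it is normal in $\Lambda$. It fixes the support of the measure, so its image in $U$ is discrete. That image is contracted by $\gamma$, and is therefore trivial. Thus $\tau$ is injective. Its image is dense, since $\Lambda_0$ is not cyclic.

Choose $t_0,t_1\in\Lambda_0$ with $\tau(t_1)/\tau(t_0)$ irrational, and apply Denjoy's theorem to $t_1$ on the circle $F/\langle t_0\rangle$. We obtain a topological coordinate $y$ on $F$ in which $\Lambda_0$ acts by the translations $\tau$. Since $\Lambda$ normalizes $\Lambda_0$, it acts by affine maps in this coordinate. Let $\chi(\lambda)$ be the linear part of $\lambda$.

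\emph{Step 2: the number field.} The group $\Lambda_0$ is a lattice in $\fu\oplus\R$, preserved by the maps $(\Ad p(\lambda),\chi(\lambda))$. So the numbers $\chi(\lambda)$ are units which generate a number field $\kk\subset\R$, and $\Q\,\tau(\Lambda_0)$ is a $\kk$-vector space. The number $\zeta=\chi(\gamma)$ is a simple eigenvalue of $\gamma$ on $\fu\oplus\R$, and the only one of modulus greater than one. Hence $\kk=\Q(\zeta)$ and this vector space has dimension one. Calling the given real place $v_0$, we get
\[
\fu=\prod_{v\ne v_0}\kk_v,
\]
with $\lambda$ acting by multiplication by $\chi(\lambda)$.

The cocompact lattice $\overline\Gamma/U$ of $L$ thus acts on $\fu$ through an abelian group. By the Borel density theorem, the noncompact simple factors of $L$ act trivially on $\fu$. So, for each factor $G_i\not\subset Q$, the group $Q\cap G_i$ is a minimal parabolic subgroup with abelian unipotent radical. Therefore $\g_i\cong\mathfrak{so}(n_i,1)$, and $\gamma$ acts on $\fu\cap\g_i$ by a similarity.

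We claim that $\fu\cap\g_i$ is a single $\kk_v$. The argument is Smyth's for Pisot numbers \cite{Smy}. Otherwise there are conjugates $\zeta_1,\zeta_2\ne\zeta$ of $\zeta$ with $\zeta_1\bar\zeta_1=\zeta_2\bar\zeta_2$ and $\zeta_2\notin\{\zeta_1,\bar\zeta_1\}$. Apply a Galois automorphism taking $\zeta_1$ to $\zeta$. The right side then has modulus less than one. The left side has modulus at least one, since $\zeta$ has norm $\pm1$ and its other conjugates lie in the unit disc. This proves the claim.

Hence $\Ad G=G''\times G_\kk$, where $G''$ is the product of the factors contained in $Q$. At a complex place the conformal structure of $\fu\cap\g_i$ agrees with that of $\kk_v$, because multiplication by a nonreal number preserves only one conformal structure.

\emph{Step 3: commensurability.} In this step replace $\Lambda$ by its image in $\Ad G\times\Aff(\R)$. It is a discrete subgroup of $G''\times(\mathcal O^\times\ltimes(\kk\otimes\R))$. Its pure translations form a lattice $\Lambda_1$ commensurable with $\mathcal O$.

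The quotient $\Lambda/\Lambda_1$ is a cocompact lattice in $G''\times\mathcal O^\times$. It meets $G''$ in a cocompact lattice $\Gamma''$, which has finite index in its normalizer. So $\Lambda/\Lambda_1$ is commensurable with $\Gamma''\times\mathcal O^\times$. Choose $\lambda_1\in\Lambda$ over an element $(e,u)$ with $u\ne1$. After conjugating by a translation, $\lambda_1$ is linear. If $\lambda\in\Lambda$ has translation part $b$, its commutator with $\lambda_1$ shows that $(u-1)b\in\Lambda_1$. Thus $\Lambda$ has finite index in $(\Lambda/\Lambda_1)\ltimes(u-1)^{-1}\Lambda_1$, and it is commensurable with $\Gamma''\times\Lambda_\kk$.

\emph{Step 4: regularity of the coordinate.} Normalize $y$ so that $h=\gamma^{-2}$ is $y\mapsto\kappa y$, with $0<\kappa<1$. By Herman \cite[Chapter VII]{Her}, a $C^2$ circle diffeomorphism with irrational rotation number has nontrivial iterates converging to the identity in the $C^1$ topology. So there are $u_j\in\Lambda_0$ with $\tau_j=\tau(u_j)>0$ and $u_j\to\mathrm{id}$ in $C^1$ on compact sets.

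Let $z=z(y)$ be a $C^2$ coordinate on $F$ vanishing at $y=0$. For positive integers $m$ and $n$,
\[
z(m\tau_j)/z(\tau_j)\to m,\qquad z(\kappa^{-n}\tau_j)/z(\tau_j)\to h'(0)^{-n}.
\]
By monotonicity, $|h'(0)^{-n}-\kappa^{-n}|\le1$ for every $n$. So $h'(0)=\kappa$. By Sternberg's theorem we can now choose a global coordinate $z$ in which $h$ is linear. It is $C^1$, and it is $C^\infty$ if the action is.

Choose $n_j$ such that, along a subsequence, $\kappa^{-n_j}\tau_j\to b\ne0$. The maps $h^{-n_j}u_jh^{n_j}$ converge to $y\mapsto y+b$, and their $z$-derivatives converge to $1$ locally uniformly. So $y\mapsto y+b$ is also a translation in $z$. The same holds for its conjugates by powers of $h$, which generate a dense group of translations. Hence $z$ is a multiple of $y$.
\end{proof}

\section{Factors of real rank one}\label{rankone}

In this section the action has codimension one and $E$ is oriented. We identify each $E_x$ with $\R$. When a rank one factor is singled out, we call it $G_1$ and write $G'=G_1'$. We denote its symmetric space by $X_1$, and put $P_1=P\cap G_1$, $A_1=A\cap G_1$ and $N_1=N\cap G_1$.

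\subsection{Minimal actions}

\begin{proposition}\label{minimal}
If the action is minimal and $O_1\ne\emptyset$, then all orbits of $G'$ are compact.
\end{proposition}

The proof follows Molino's approach to Riemannian foliations, in low regularity.

\begin{proof}
By minimality $O_1=M$. So $f^1$ is injective on each fiber of $TM/\g'$. Put $\varrho(f)=\int|f|/(1+|f|)\,dm_K$, and choose $\delta>0$ below the minimum of $\varrho(f_v^1)$ on the unit sphere bundle of $TM/\g'$. Since $\varrho$ is strictly increasing along rays, the sets $\{v:\varrho(f_v^1)\le\delta\}$ are compact star-shaped neighborhoods of zero which vary continuously. They are $G'$-invariant by \eqref{invariance}. Their ellipsoids of inertia define a continuous $G'$-invariant metric on $TM/\g'$. A basis of $\g_1$ and its positive unit normal then give a continuous $G'$-invariant framing.

\emph{Step 1: a Lie group.} We claim that $Y=\widetilde{G'}\backslash\widetilde M$ is a Hausdorff manifold.

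Suppose that there is a $G$-invariant probability measure. The associated transverse measure has full support and no atoms. Parametrizing the integral curves of a transverse vector field by this measure gives a topological flow which permutes the $G$-orbits. Hence $\widetilde M$ is the product of an orbit and one such curve. So $\widetilde M\cong\widetilde G\times\R$, and the claim holds.

Suppose that there is no such measure. The group $G'$ preserves a metric on $E$, so by Lemma \ref{sign} some element of $A_1$ contracts $E$ exponentially at some point. By Lemma \ref{Oi}(1) and minimality, $O_j=\emptyset$ for $j\ne1$. Integrate the $\g'$-valued form $\sum_{j\ne1}f^j$ as in Proposition \ref{product}. We get $\widetilde M\cong\widetilde{G'}\times Y$, with $\pi_1M$ acting by right translations on the first factor. This proves the claim.

The framing and the map $f^1$ descend to $Y$. Let $\mathcal L$ be the closure of the image of $\pi_1M$ in the isometry group of $Y$. It is locally compact and acts properly. Its elements are $C^1$ and preserve the framing, since uniform convergence of maps preserving a continuous framing implies convergence of their derivatives. They commute with $\widetilde G_1$ and preserve $f^1$. By \cite[\S\S5.1--5.2]{MZ}, $\mathcal L$ is a Lie group and its action is $C^1$. The action is free, by Bochner's linearization of the compact isotropy groups. If there is no invariant measure, then $\pi_1M$ is a cocompact lattice in $\widetilde{G'}\times\mathcal L$, so $\mathcal L$ is unimodular.

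If $\mathcal L$ is discrete, the $G'$-orbits are closed and we are done. Suppose it is not.

\emph{Step 2: an invariant subbundle.} The tangent spaces of the $\mathcal L$-orbits define a nonzero continuous $G$-invariant subbundle $\mathcal D\subset TM/\g'$. Put $\fl_x=\mathcal D_x\cap\g_1$. If $y\in Y$ corresponds to $x$, then $\fl_x$ is the Lie algebra of the stabilizer in $\widetilde G_1$ of the orbit $\mathcal Ly$. Consequently
\begin{equation}\label{stable}
f^1(\mathcal D_x)\ \text{ and }\ f^1(T_xM)\ \text{ are invariant under }\exp\fl_x.
\end{equation}
By minimality $\dim\fl_x$ is constant, so $\fl_x$ depends continuously on $x$. By \eqref{stable} and Lemma \ref{Oi}(2), $\fl_x\ne\g_1$. If $\fl_x=0$, then $\mathcal D$ is an invariant complement to $\g_1$. Choosing the $\g_1$-component of $\omega_0$ to vanish on $\mathcal D$ in \eqref{limit} would give $f^1|\mathcal D=0$, contrary to injectivity. So $\fl_x\neq0$.

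The image of $x\mapsto\fl_x$ is a compact minimal subset of a Grassmannian. It contains a fixed point of the split solvable group $A_1N_1$, so it is a single orbit. The normalizer of this fixed subalgebra is a proper subgroup containing $A_1N_1$, and so lies in $P_1$. We obtain a continuous equivariant map $\xi:M\to G_1/P_1$. In particular there is no invariant measure, and $\mathcal L$ is unimodular. For $x$ over the base point, $\fl_x\subset\fp_1$ and $\fl_x\cap\fn_1\ne0$.

\emph{Step 3: volume.} Computing with the Iwasawa decomposition and $K$-invariant metrics, we find $\sigma\in(0,1]$ such that
\[
|\det(g|\fl_x)|=\Jac(g,\xi(x))^{-\sigma}\qquad(g\in G_1).
\]
Here $\sigma=1$ exactly when $\fl_x\supset\fn_1$ over the base point. Unimodularity gives a continuous $G$-invariant density on $\mathcal D$. So $\mathcal D_x\ne\fl_x$, hence $\mathcal D_x/\fl_x\cong E_x$, and
\begin{equation}\label{jac}
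\|g|E_x\|\asymp\Jac(g,\xi(x))^\sigma,
\end{equation}
uniformly in $g\in G_1$ and $x\in M$. Integrate against a $K$-invariant volume on $M$. The left side is comparable to the Jacobian of $g$ on $M$, so its integral is bounded below. If $\sigma<1$, the integral of the right side tends to zero as $g\to\infty$. Thus $\sigma=1$.

\emph{Step 4.} Take $x$ over the base point, $v\in\mathcal D_x\setminus\fl_x$, and $w=f_v^1\notin\g_1$. By \eqref{stable}, $N_1$ acts on the line $f^1(\mathcal D_x)/\fl_x$. By \eqref{jac} this action is bounded, hence trivial. So $w$ generates a finite-dimensional unipotent $N_1$-module. On the open $N_1$-orbit in the flag manifold, $w$ is therefore a polynomial vector field, and $[\fn_1,w]\subset\fp_1$.

Let $\alpha$ be the simple root of $G_1$. Write $w=\sum w_j$, where $w_j$ has weight $j\alpha$ under $A_1$. For $j\le-2$ we have $[\g_\alpha,w_j]=0$, since $\fp_1$ has no negative weights. Now $\g_\alpha$ generates $\fn_1$, and $N_1$-invariant fields have positive weights. So $w_j=0$ for $j\le-2$.

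If $\g_1=\mathfrak{sl}(2,\R)$, this says that $w$ is a polynomial of degree at most two. Then $w\in\g_1$, a contradiction. Otherwise take $a=\exp H\in A_1$ with $\alpha(H)=1$. As $\dim\fn_1\ge2$, \eqref{jac} gives $\|a^n|E_x\|=O(e^{-2n})$. So $e^na^nw\to0$ in $\X_1/\g_1$. But $w$ is a sum of eigenvectors of $a$ with eigenvalues at least $e^{-1}$. Again $w\in\g_1$, a contradiction.
\end{proof}

\subsection{A criterion for compact orbits}\label{criterion}

Suppose a cocompact lattice $\Gamma'\le G'$ fixes $x$. Suppose also that $s$ is small and $h_{\gamma,x}(s)=s$ for $\gamma$ in a finite generating set. By \eqref{holonomy} and \eqref{cocycle}, the elements $\rho_{\gamma,x}(s)$ define a homomorphism from $\Gamma'$ to the stabilizer of $\phi_x(s)$, close to the inclusion. If their $G_1$-components are trivial, then $G'\phi_x(s)$ is compact by \cite{Weil}. We will check triviality with the following lemma.

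\begin{lemma}\label{two}
Let $\delta_1,\delta_2\in G_1$ be loxodromic elements with distinct repelling points. They have neighborhoods $V_1,V_2$ with the following property. Suppose that the closure of the conjugacy class of $\sigma\in G_1$ contains $e$. Suppose also that, for $j=1,2$, there is a sequence with $g_0=e$ and $g_{n+1}\in V_jg_n$ such that $g_n\sigma g_n^{-1}$ is bounded. Then $\sigma=e$.
\end{lemma}

\begin{proof}
Fix $o\in X_1$. If $V_j$ is small, then $g_n^{-1}o$ is a quasi-geodesic whose endpoint is close to the repelling point of $\delta_j$. Since $\sigma$ moves these points a bounded distance, it fixes the endpoint. So $\sigma$ fixes two points of $\partial X_1$. But $\sigma$ is the exponential of a nilpotent element, and a nontrivial element of that kind fixes only one.
\end{proof}

\subsection{Exceptional minimal sets}

\begin{proposition}\label{exceptional}
Let $\mathcal M$ be an exceptional minimal set. For some rank one factor $G_1$, all orbits of $G'$ in a neighborhood of $\mathcal M$ are compact.
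\end{proposition}

\begin{proof}
\emph{Step 1: one compact orbit.} Let $G/\Delta\subset\mathcal M$ be a semiproper orbit. By Theorem \ref{foliations}, it has infinitely many ends, and $\mathcal M$ carries no invariant probability measure. Hence $L^2(G/\Delta)$ has no almost invariant vectors, and its space of coboundaries is closed.

Since $M$ is compact, all conjugates of $\Delta$ meet a fixed neighborhood of $e$ trivially. So each end has infinite volume. Take a continuous function $u$ on $G/\Delta$ which is locally constant outside a compact set and takes different values on two ends. Then $g\mapsto gu-u$ is a cocycle in $L^2(G/\Delta)$ which is not a coboundary. By Theorem \ref{shalom}, there is a factor $G_1$ without property (T), hence of rank one, such that $G'$ fixes a nonzero vector of $L^2(G/\Delta)$.

Let $S$ be the closure of the projection of $\Delta$ to $G_1$. The fixed vector is constant on the fibers $(S\times G')/\Delta$ of $G/\Delta\to G_1/S$. So these fibers have finite volume, and $\Delta$ is a lattice in $S\times G'$. It is cocompact, by the uniform discreteness above. Thus $S$ is unimodular. The fibers are compact and connected, so $S\backslash X_1$ has infinitely many ends.

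Suppose that $S$ is not discrete. Then $S=G_1$, or the normalizer of $S^0$ preserves a proper totally geodesic subspace of $X_1$, or it fixes a point of $\partial X_1$. In the last case, unimodularity implies that $S$ preserves a horosphere or a geodesic. So $S\backslash X_1$ is a point, or the quotient by $S$ of the normal bundle of a connected invariant submanifold of positive codimension. It then has at most two ends. Therefore $S$ is discrete, and $\Delta'=\Delta\cap G'$ is a cocompact lattice in $G'$.

\emph{Step 2: contraction.} The set $G'\cdot\operatorname{Fix}(\Delta')$ is compact and $G$-invariant, so it contains $\mathcal M$. Let $x\in\mathcal M$. There are $s_n\to0$, $s_n\ne0$, such that $\phi_x(s_n)$ is fixed by $g_n\Delta'g_n^{-1}$, with $g_n\to g$ in $G'$. Then $g\Delta'g^{-1}$ fixes $x$, and the holonomy of each of its elements fixes $s_n$ for large $n$. So every $x\in\mathcal M$ is fixed by a cocompact lattice of $G'$ which acts trivially on $E_x$.

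Let $\mu$ be a $P$-invariant probability measure on $\mathcal M$. By the above, $\lambda_\mu$ vanishes on $\fa\cap\g'$. By Lemma \ref{sign}, an element $a\ne e$ in the positive chamber of $A_1$ has negative transverse exponent on a set of positive $\mu$-measure. As $\mu$ is $N_1$-invariant, this set contains points $x$ and $ux$ with $u\in N_1\setminus\{e\}$. Thus $\delta_1=a$ and $\delta_2=u^{-1}au$ both contract $E_x$ exponentially, and their repelling points are distinct.

\emph{Step 3: a neighborhood.} Let $\Gamma'\le G'$ be a cocompact lattice fixing $x$ and acting trivially on $E_x$. Let $\gamma$ belong to a finite generating set, and let $\delta\in\{\delta_1,\delta_2\}$. Define $h_n=h_{\delta^n,x}$ and $\rho_n=\rho_{\delta^n,x}$ by iterating \eqref{cocycle}. The usual $C^2$ distortion estimate gives an interval around $0$ on which all the $h_n$ are defined and contract exponentially, and on which $h_n/h_n'(0)$ converges to a diffeomorphism $\psi$.

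Since $\gamma$ and $\delta$ commute, $h_n\circ h_{\gamma,x}=h_{\gamma,\delta^nx}\circ h_n$. Also $h_{\gamma,\delta^nx}(s)=s+O(s^2)$, uniformly in $n$. In the limit $\psi\circ h_{\gamma,x}=\psi$, so $h_{\gamma,x}$ is the identity near $0$. Then \eqref{cocycle} gives
\[
\rho_n(s)\,\rho_{\gamma,x}(s)\,\rho_n(s)^{-1}=\rho_{\gamma,\delta^nx}(h_ns)\longrightarrow\gamma.
\]
By Lemma \ref{two}, the $G_1$-component of $\rho_{\gamma,x}(s)$ is trivial for small $s$. So the $G'$-orbits near $x$ are compact. The $G$-saturation of a neighborhood of $x$ contains $\mathcal M$, which finishes the proof.
\end{proof}

\subsection{Orbits accumulating on a compact orbit}

\begin{proposition}\label{collar}
Suppose a noncompact orbit accumulates on a compact orbit $Gx$, say from the side $t>0$ of the transversal $\phi=\phi_x$. Let $G_1$ be any rank one factor. Then one of the following holds for all small $t>0$:
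\begin{enumerate}
\item the orbit $G'\phi(t)$ is compact;
\item the orbit $G'\phi(t)$ is not compact, and $\phi(t)\notin O_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The stabilizer of $x$ has a finite index subgroup $\Gamma=\Gamma_0\times\Gamma''\le G_0\times G''=G$, where $\Gamma_0$ is an irreducible lattice in $G_0\supset G_1$. Fix finite symmetric generating sets $S_0$ and $S''$, and omit $x$ from the notation \eqref{holonomy}. Only finitely many relations of $\Gamma$ are used below, so we may work on one small interval $[0,\varepsilon)$.

The common fixed points of $S_0\cup S''$ do not accumulate at $0$. Indeed, such points would bound arbitrarily thin invariant collars of $Gx$, and no other orbit could accumulate on this side.

Let $S$ be a finite symmetric subset of $\Gamma$ with no common fixed point in $(0,\varepsilon)$, and put $T(t)=\min_{\gamma\in S}h_\gamma(t)$. Then $T$ is increasing and continuous, and $T^n(t)$ decreases to $0$. The map $T$ commutes with every holonomy that commutes with $S$. Moreover
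\begin{equation}\label{steps}
\gamma\in S,\quad h_\gamma(t)=Tt\quad\Longrightarrow\quad h_\gamma[Tt,t]\subset[T^2t,Tt].
\end{equation}

\emph{Case 1: the common fixed points of $S''$ accumulate at $0$.} Then those of $S_0$ do not. Otherwise the largest $S_0$-fixed point not exceeding a small $S''$-fixed point would be fixed by both sets. By Thurston's stability theorem $\Gamma_0$ has rank one, so $G_0=G_1$ and $G''=G'$. We may assume that $S_0$ contains two loxodromic elements with no common fixed point in $\partial X_1$. Define $T$ using $S_0$.

We follow the proof of Kopell's lemma. Let $t_0$ be a small $S''$-fixed point. The interval $I=[Tt_0,t_0]$ is $S''$-invariant. By \eqref{steps}, there are successively longer words in $S_0$ which map $I$ into the intervals $T^nI$. These intervals have disjoint interiors, so the words have uniformly bounded distortion on $I$. For $\gamma\in S''$ we have $h_\gamma'(0)=1$. Conjugating $h_\gamma^m$ by these words and letting $n\to\infty$ bounds its derivative on $I$, independently of $m\in\Z$. Hence $h_\gamma$ is the identity on $I$, and so on $[0,t_0]$.

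For $\gamma\in S''$ and $\delta\in S_0$ we now have
\[
\rho_\gamma(h_\delta t)=\rho_\delta(t)\rho_\gamma(t)\rho_\delta(t)^{-1}.
\]
Let $\sigma$ be the $G_1$-component of $\rho_\gamma(t)$. Following the iterates $T^nt$ shows that the closure of its conjugacy class contains $e$. Each of our two loxodromic elements, or its inverse, maps $[0,t]$ into itself and can be iterated there indefinitely. Lemma \ref{two} gives $\sigma=e$ for small $t$. By Subsection \ref{criterion}, (1) holds.

\emph{Case 2: $S''$ has no common fixed point in $(0,\varepsilon)$.} Define $T$ using $S''$. Choose compact sets $D_0\subset\operatorname{int}D\subset G_0$ with $e\in D_0$ and $D_0\Gamma_0=G_0$. Enlarge $S_0$ so that $D\subset D_0S_0$. There is $m$ such that $h_\delta T^m\le T$ near $0$ for all $\delta\in S_0$. This holds on one fundamental interval of $T$ when $m$ is large, and it propagates by commutation.

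Let $d\in D$ and let $t>0$ be small. Let $w$ be a word of length $m$ in $S''$ which follows $T$ starting from $t$. Choose $\delta\in S_0$ with $d\delta^{-1}\in D_0$, and put $t^+=h_{\delta w}(t)\le Tt$. Then
\[
d\phi(t)=d\,\rho_{\delta w}(t)^{-1}\phi(t^+).
\]
The $G_0$-component $d^+$ of $d\rho_{\delta w}(t)^{-1}$ is close to $d\delta^{-1}$, so it lies in $D$. Thus an element of $G''$ maps $d\phi(t)$ to $d^+\phi(t^+)$. By \eqref{steps}, $h_{\delta w}$ maps $[Tt,t]$ into $[Tt^+,t^+]$.

Iterate this, starting from $d=e$. We obtain $g_n\in G''\subset G'$ with $g_n\phi(t)\in D\phi(t_n)$ and $t_{n+1}\le Tt_n$. The successive images of $[Tt,t]$ have disjoint interiors, and the maps $h_{\delta w}$ come from a finite list. Bounded distortion gives $\|g_n|E_{\phi(t)}\|\to0$. By Lemma \ref{Oi}(1), $\phi(t)\notin O_1$. The orbit $G'\phi(t)$ accumulates on $Gx$, so it is not compact.
\end{proof}

\section{Proof of the classification}\label{end}

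\begin{proof}[Proof of Theorem \ref{main}]
The action is non-expanding by Lemma \ref{sign}, so the sets $O_i$ are defined. We first show that either (3) holds or $\Omega$ is disjoint from every $O_i$. For this we may pass to the double cover which orients $E$. If the action is minimal, the assertion is Proposition \ref{minimal}. Assume that it is not.

For each rank one factor $G_i$, let $\Omega_i$ be the interior of the set of points of $\Omega$ with compact $G_i'$-orbit. Let $\Omega_0$ be the interior of the set of $x\in\Omega$ such that, for every rank one factor $G_i$, the orbit $G_i'x$ is noncompact and $x\notin O_i$. These sets are open and invariant. They are pairwise disjoint, because compactness of $G_i'x$ and $G_j'x$ for $i\ne j$ implies compactness of $Gx$.

The closure of any orbit in $\Omega$ contains an exceptional minimal set or a compact orbit. By Propositions \ref{exceptional} and \ref{collar}, the orbit meets $\Omega_0$ or some $\Omega_i$. Since $\Omega$ is connected, it equals one of these sets. This proves the assertion.

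Suppose now that $\Omega$ is disjoint from every $O_i$. If $\Omega=M$, then Proposition \ref{arithmetic} gives (1) or (2). Otherwise, the metric completion of $\Omega$ is a manifold whose boundary is a nonempty union of compact orbits. The form $\omega$ extends continuously to it. The construction in Proposition \ref{product} identifies the completion with $(G\times F)/\Lambda$, where $F$ is an interval with at least one endpoint. A subgroup of index at most two in $\Lambda$ fixes this endpoint, and $p$ maps it isomorphically onto the stabilizer of a point in a compact orbit. So $\Gamma=p(\Lambda)$ is a cocompact lattice. The finite group $\ker p$ acts freely on the interior $I$ of $F$, so it is trivial. Hence $\Omega\cong G\times_\Gamma I$, which is (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{irreducible}]
Suppose first that there is a compact orbit. By hypothesis, the stabilizer of a point in any compact orbit has no irreducible factor of rank one. By Thurston's stability theorem, the union of the compact orbits is open. It is also closed, so it equals $M$. For each rank one factor $G_i$, the group $G_i'$ has dense orbits in each $G$-orbit. So $f^i(T_xM)$ is $G_i$-invariant, by \eqref{invariance} and continuity. Lemma \ref{Oi}(2) gives $O_i=\emptyset$. By Proposition \ref{arithmetic}, $M$ is the suspension of a circle action all of whose orbits are finite. That action has finite image, so (1) holds.

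Suppose next that there is no compact orbit. By Proposition \ref{exceptional} the action is minimal. By Theorem \ref{main}, either (2) holds or $M$ is the suspension of a minimal action of a cocompact lattice $\Gamma$ on the circle. If $\Gamma$ preserves a probability measure, its action is topologically conjugate to an isometric one. The image is then virtually abelian, and so it is finite if $\Gamma$ has no factor of rank one. This is (1).

Otherwise, pass to a finite index subgroup which preserves orientation and is a product of irreducible lattices. It is still minimal. A factor which preserves a probability measure has a finite orbit, since otherwise the measure would be unique and hence invariant under the whole product. The union of its finite orbits is closed and invariant, so that factor acts through a finite group. Therefore some factor $\Gamma_1$ preserves no probability measure.

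The minimal set of $\Gamma_1$ is unique, so it is the whole circle. The centralizer of such an action is finite \cite[\S5.2]{Ghys01}, so the other factors act through finite groups. By hypothesis, $\Gamma_1$ then has rank at least two. Theorem \ref{ghys} gives an equivariant map $S^1\to\R\mathrm P^1$, which is a covering by minimality. Suspending it over a finite index subgroup of $\Gamma$ gives (3).
\end{proof}

\end{document}
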